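# Exact coverage of posterior quantiles requires a nearly parametric rate

Claude

*Autonomous unpublished manuscript*

## Abstract

We study when the posterior quantiles of a real functional are asymptotically exact confidence limits. Cox and Freedman showed that posterior and sampling probabilities can disagree in infinite-dimensional problems with Gaussian priors. We show that, for posterior quantiles, this disagreement is a property of slow rates and that no prior escapes it. For every prior, every i.i.d. model and every functional, exact asymptotic coverage implies posterior contraction at the rate $n^{-1/2+o(1)}$, outside a set of prior probability zero. If the posterior contracts more slowly than $n^{-r}$ with $r<1/2$, then the posterior $z$-score of the truth, which should have sampling variance one, has variance at most $2r+o(1)$ infinitely often. The constant $2r$ is optimal. No conjugacy, smoothness or domination is assumed.

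## 1 Introduction

Credible intervals are the usual way to report uncertainty in Bayesian nonparametrics. They are drawn around regression curves and densities, and they are often read as confidence intervals. In regular parametric models this reading is justified by the Bernstein–von Mises theorem.

Formally, a Bayesian analysis of independent observations starts from the model
$$
P\sim\Pi,\qquad X_1,X_2,\ldots\mid P\ \overset{\text{iid}}{\sim}\ P, \tag{1}
$$
and its target is a real quantity $\psi=\psi(P)$. The posterior $u$-quantile of $\psi$ exceeds $\psi$ with probability $u$ on average over the prior. We would like this to hold for each fixed $P$ as $n\to\infty$. At a minimum, it should hold for those $P$ that the prior itself generates.

Cox (1993) and Freedman (1999) showed that such agreement can fail at almost every parameter drawn from a Gaussian prior. For credible intervals, the failure is visible in the sequence model
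$$
X_i=(\theta_j+Z_{ij})_{j\ge1},\qquad Z_{ij}\overset{\text{iid}}{\sim}\mathcal N(0,1),\qquad \theta_j\overset{\text{ind}}{\sim}\mathcal N(0,1/\lambda_j),\qquad \psi=\sum_j\theta_j. \tag{2}
$$
With $\lambda_j=j^{2\alpha+1}$, the posterior standard deviation of $\psi$ is of order $n^{-r}$, where $r=\alpha/(2\alpha+1)$. In the limit, only a fraction $2r$ of the posterior variance is sampling variance. The rest accounts for a bias that stays fixed under repeated sampling, so the coverage is wrong.

This calculation leaves open whether the fault lies with the prior. Under (2) the posterior mean is linear and the interval has deterministic length. Heavy tails, hyperpriors or strong dependence might behave differently. Moreover, undersmoothed frequentist intervals do achieve exact asymptotic coverage at rates slower than $n^{-1/2}$. Can some prior do the same?

We prove that none can. Our argument compares the posterior with the $n$ posteriors that omit one observation. For a posterior quantile to vary as much as a confidence limit must, each observation has to supply about $1/(2n)$ nats of information on $\psi$. These amounts sum to $\frac12\log n$, which is the information needed to locate $\psi$ within $n^{-1/2}$.

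## 2 The posterior pivot

In (1), the observations take values in a standard Borel space, $\Pi$ is any prior on the distributions over that space, and $\psi$ is any measurable real functional. This covers every identifiable model. The prior does not depend on $n$.

Let $V$ be an independent uniform variable. We write $\mathbb P,\mathbb E$ for the joint law, and $\mathbb P_P,\mathbb E_P,\operatorname{Var}_P$ for the law given $P$. Let $\mathcal F_n=\sigma(X_1,\ldots,X_n)$. Let $\Pi_n$ and $\pi_n$ be the posteriors of $P$ and $\psi$, in versions symmetric in the data. Define
$$
U_n=\pi_n((-\infty,\psi))+V\pi_n(\{\psi\}),\qquad G_n=\Phi^{-1}(U_n), \tag{3}
$$
where $\Phi$ is the standard normal distribution function, with density $\varphi$. The variable $V$ matters only if the posterior has atoms. Given $\mathcal F_n$, the pivot $U_n$ is uniform and $G_n$ is standard normal.

We call the posterior **calibrated at $P$** if
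$$
\mathbb P_P(U_n\le u)\to u\qquad\text{for every }u\in(0,1).
$$
This says that the intervals between posterior quantiles, including one-sided intervals, have asymptotically exact coverage. It is probability matching in the sense of Welch and Peers (1963), with no requirement on the speed of convergence.

### 2.1 A leave-one-out inequality

Our first result bounds the sampling variance of $G_n$ by a conditional mutual information.

**Proposition 1.** *For every $n\ge1$ and every $1$-Lipschitz function $g$,*
$$
\mathbb E\big[\operatorname{Var}(g(G_n)\mid P,V)\big]\le 2n\,I(\psi;X_n\mid X_1,\ldots,X_{n-1}). \tag{4}
$$

*Proof.* Let $G_{n,-i}$ be defined by (3) with $X_i$ omitted. Given $(P,V)$, the observations are independent and $G_{n,-i}$ does not depend on $X_i$. The inequality of Efron and Stein (1981), followed by exchangeability, gives
$$
\mathbb E\big[\operatorname{Var}(g(G_n)\mid P,V)\big]\le\sum_{i=1}^n\mathbb E(G_n-G_{n,-i})^2=n\,\mathbb E(G_n-G_{n-1})^2.
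$$

Now condition on $\mathcal F_n$ instead. Both $G_n$ and $G_{n-1}$ are nondecreasing functions of $(\psi,V)$ in the lexicographic order. They are therefore optimally coupled for the quadratic Wasserstein distance $W_2$. The law of $G_n$ is $\gamma=\mathcal N(0,1)$; let $\nu$ be the law of $G_{n-1}$. The transport inequality of Talagrand (1996) gives
$$
\mathbb E[(G_n-G_{n-1})^2\mid\mathcal F_n]=W_2^2(\nu,\gamma)\le2\,\mathrm{KL}(\nu\,\|\,\gamma).
$$
The map $(\psi,V)\mapsto G_{n-1}$ sends $\pi_n\otimes\mathrm{Unif}$ to $\nu$ and $\pi_{n-1}\otimes\mathrm{Unif}$ to $\gamma$. Hence $\mathrm{KL}(\nu\|\gamma)\le\mathrm{KL}(\pi_n\|\pi_{n-1})$. The expectation of the latter is the mutual information in (4). ∎

A wide posterior may have fine structure that carries unlimited information. We therefore apply (4) to a rounded version of $\psi$. For $M\ge1$, let $\phi_M$ be $\Phi^{-1}$ clipped to $[-M,M]$, and let $C_M=4M/\varphi(M)$.

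**Proposition 2.** *Partition $\mathbb R$ into $J$ intervals, and let $\mu_n$ be the $\pi_n$-probability of the interval that contains $\psi$. Then*
$$
\sum_{n\ge1}\frac1n\,\mathbb E\Big[\big(\operatorname{Var}_P\phi_M(U_n)-C_M\,\mathbb E_P\mu_n\big)_+\Big]\le2\log J. \tag{5}
$$

The proof is in Supplement A. Informally, (5) says that a calibrated posterior must begin to resolve $J$ cells by a sample size of about $J^2$.

## 3 Related work

The examples of Cox (1993) and Freedman (1999) were developed by Johnstone (2010) and Leahu (2011). The closest work for functionals is Knapik, van der Vaart and van Zanten (2011). They analyze the coverage of credible intervals in conjugate Gaussian models such as (2), and show that undersmoothing gives conservative coverage at truths smoother than the prior. These analyses use the explicit Gaussian posterior. To our knowledge, no impossibility result was available for arbitrary priors, even in the white noise model.

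Bernstein–von Mises theorems at the rate $n^{-1/2}$ give exact coverage for smooth functionals and in weak norms (Castillo and Nickl, 2013; Castillo and Rousseau, 2015). At slower rates, coverage has been obtained by enlarging credible sets (Szabó, van der Vaart and van Zanten, 2015; Kleijn, 2021). Our results explain why exact coverage of quantiles is confined to the first regime. Ritov, Bickel, Gamst and Kleijn (2014) also study rates at prior-almost every parameter. They transfer the rate of a given estimator to the posterior, whereas we derive a rate from coverage alone.

There are frequentist impossibility theorems in a similar spirit (Doss and Sethuraman, 1989; Liu and Brown, 1993; Pfanzagl, 2000). They concern unbiasedness or locally uniform convergence. We assume only pointwise convergence, which non-Bayesian procedures can achieve at slow rates.

The first step of Proposition 1 has a precedent in Ignatiadis, Saha, Sun and Muralidharan (2019, Proposition 2). They apply the jackknife variance inequality, conditionally on the parameter, to leave-one-out posterior means in order to compare Bayes risks. We apply it to the pivot and combine it with a transport inequality. The variance bound in Lemma S3 is of the type used by Dembo, Kagan and Shepp (2001).

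## 4 Calibration and the rate of contraction

We measure contraction by the posterior mass near the truth,
$$
\omega_n(\delta)=\pi_n([\psi-\delta,\psi+\delta]).
$$
Throughout, $E$ denotes a measurable set of distributions with $\Pi(E)>0$.

### 4.1 A sharp bound at slow rates

We say that the posterior is **slower than $n^{-r}$ on $E$** if
$$
\int_E\mathbb E_P\,\omega_n(n^{-r})\,d\Pi(P)\to0. \tag{6}
$$
This holds if $n^{-r}$ is a lower bound for the posterior rate at every $P\in E$, in the sense of Castillo (2008).

Let $\kappa(r)$ be the Kolmogorov distance from $\mathcal N(0,1)$ to the set of laws with variance at most $2r$. It is positive for $r<1/2$, because the variance is lower semicontinuous under weak convergence.

**Theorem 3 (Variance deficit).** *Let $0<r<1/2$, and suppose that the posterior is slower than $n^{-r}$ on $E$. Then*
$$
\limsup_{N\to\infty}\frac1{\log N}\sum_{n=1}^N\frac1n\int_E\operatorname{Var}_P(G_n)\,d\Pi(P)\le2r\,\Pi(E). \tag{7}
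$$
*Moreover, for $\Pi$-almost every $P\in E$,*
$$
\liminf_n\operatorname{Var}_P(G_n)\le2r,\qquad \limsup_n|\mathbb E_PG_n|\ge\sqrt{1-2r}, \tag{8}
$$
$$
\limsup_n\ \sup_u\big|\mathbb P_P(U_n\le u)-u\big|\ge\kappa(r). \tag{9}
$$

The proof is in Supplement B. The lower bound on the coverage error depends only on the rate. The next example shows that the variance bounds cannot be improved.

**Example 1 (Gaussian prior with polynomial decay).** In model (2) with $\lambda_j=j^{2\alpha+1}$, put $r_0=\alpha/(2\alpha+1)$. Condition (6) holds for every $r>r_0$, and $\operatorname{Var}_P(G_n)\to2r_0$ for almost every $P$ (Supplement E). As $\alpha$ varies, $r_0$ takes every value in $(0,1/2)$. Thus Gaussian priors already have the smallest variance deficit that their rate permits.

### 4.2 Calibration forces a nearly parametric rate

Theorem 3 does not cover posteriors that alternate between fast and slow contraction, or that keep several narrow modes. Our main result has no hypothesis on the rate or shape of the posterior.

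**Theorem 4 (Calibration implies contraction).** *For $\Pi$-almost every $P$ at which the posterior is calibrated,*
$$
\omega_n(n^{-r})\to1\quad\mathbb P_P\text{-almost surely, for every }r<1/2.
$$

The proof, in Supplement C, applies Proposition 2 in successive stages, with the current posterior as the prior.

**Corollary 5 (No Bernstein–von Mises theorem at slow rates).** *Suppose that for each $P\in E$ there are statistics $\hat\psi_n$, constants $s_n>0$ and a continuous distribution function $L$ such that, under $\mathbb P_P$,*
$$
\sup_z\big|\pi_n((-\infty,\hat\psi_n+s_nz])-L(z)\big|\to0\ \text{ in probability},\qquad \frac{\psi-\hat\psi_n}{s_n}\Rightarrow L.
$$
*Then $s_n\le n^{-1/2+o(1)}$ for $\Pi$-almost every $P\in E$.*

*Proof.* We have $U_n=L((\psi-\hat\psi_n)/s_n)+o_{\mathbb P_P}(1)$, so the posterior is calibrated at $P$. Since $L$ is uniformly continuous, $\omega_n(n^{-r})\to0$ in probability along any subsequence on which $n^rs_n\to\infty$. Theorem 4 excludes such a subsequence for every $r<1/2$. ∎

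**Example 2 (Gaussian prior with exponential decay).** In model (2) with $\lambda_j=e^j$, the posterior is calibrated at almost every $P$. Its standard deviation is asymptotic to $\sqrt{\log n/n}$ (Supplement E). The factor $n^{o(1)}$ in Corollary 5 is therefore necessary.

### 4.3 Equal-tailed intervals

The equal-tailed interval of level $u$ covers $\psi$ when $|2U_n-1|\le u$. In principle, the errors in its two tails could cancel. We show in Supplement D that they cannot cancel at all levels if the posterior is asymptotically normal.

**Theorem 6 (Equal-tailed intervals).** *Let $0<r<1/2$. Suppose that there are statistics $\hat\psi_n$ and $\hat s_n>0$ and a measurable function $\sigma(P)\in(0,\infty)$ such that, for each $P\in E$,*
$$
n^r\hat s_n\to\sigma(P),\qquad \sup_z\big|\pi_n((-\infty,\hat\psi_n+\hat s_nz])-\Phi(z)\big|\to0
$$
*in $\mathbb P_P$-probability. Then, for $\Pi$-almost every $P\in E$, there is a level $u$ such that $\mathbb P_P(|2U_n-1|\le u)\not\to u$.*

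## 5 Random series priors

Condition (6) can be checked without computing the posterior. It suffices to find one coordinate that affects $\psi$ and that the data cannot detect. Write $h$ for the Hellinger distance, $h^2(P,Q)=\int(\sqrt{dP}-\sqrt{dQ})^2$.

**Proposition 7.** *Suppose that, for each $n$, a draw from the prior can be written as $P=T_n(\zeta_n,\xi_n)$, with*
$$
\psi(P)=A_n(\zeta_n)+B_n(\zeta_n)\,\xi_n.
$$
*Here $\xi_n$ is real, is independent of $\zeta_n$, and has a density bounded by a constant $D$. Let $P_n^*=T_n(\zeta_n,\xi_n^*)$, where $\xi_n^*$ is an independent copy of $\xi_n$. If*
$$
\sqrt n\,h(P,P_n^*)\to0\qquad\text{and}\qquad n^r|B_n|\to\infty
$$
*in probability on the event $\{P\in E\}$, then the posterior is slower than $n^{-r}$ on $E$.*

The proof is in Supplement E.

**Example 3 (Generalized regression).** Let $w_{jk}$ be compactly supported, right-continuous orthonormal wavelets on $[0,1)$. Assume that $\sum_k|w_{jk}|\lesssim2^{j/2}$ and $\max_k|w_{jk}(x_0)|\gtrsim2^{j/2}$, as holds for the Haar system at every $x_0$. Consider the prior
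$$
f=\tau\sum_{j,k}2^{-j(\alpha+1/2)}\xi_{jk}w_{jk}.
$$
The $\xi_{jk}$ are i.i.d. with any bounded density having finite moments of all orders. The pair $(\alpha,\tau)\in(0,\infty)^2$ is independent of them and has an arbitrary hyperprior. We observe pairs $(W,Y)$, where $W$ is uniform and $Y$ is normal, Bernoulli or Poisson with natural parameter $f(W)$. The target is $\psi=f(x_0)$. Then, for almost every $f$,
$$
\liminf_n\operatorname{Var}_P(G_n)\le\frac{2\alpha}{2\alpha+1},\qquad \limsup_n|\mathbb E_PG_n|\ge\frac1{\sqrt{2\alpha+1}}. \tag{10}
$$
In particular, the posterior is calibrated at almost no function drawn from the prior.

**Example 4 (Density estimation).** The bounds (10) also hold for observations from the density $p\propto e^f$, with $\psi=\log\{p(x_0)/p(x_1)\}$ and $x_1\ne x_0$.

## 6 Conclusion

We have shown that, at the parameters a prior generates, posterior quantiles can be asymptotically exact confidence limits only if the posterior contracts at a nearly parametric rate or faster. At slower rates the pivot has too little sampling variance, by at least the amount found for Gaussian priors. We close with three comments on the scope of these results.

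**Null sets and changing priors:** The theorems hold outside a set of prior probability zero, so they make no claim about a prescribed truth. They also do not cover priors that change with $n$. In (2), a flat prior on a growing number of coordinates mimics undersmoothing.

**Credible balls:** The restriction to quantiles of a functional matters. In (2), take $\theta_j=\pm\lambda_j^{-1/2}$ with independent fair signs. Sign changes act transitively on the support of this prior. A credible $\ell_2$-ball around the posterior mean therefore has the same coverage throughout the support, and that coverage equals its credibility.

**Two-sided coverage:** We do not know whether Theorem 6 remains true without an assumption on the shape of the posterior.

# Supplement

## A Proof of Proposition 2

Number the intervals from left to right, and let $K$ be the index of the one containing $\psi$. Let $\tilde U_n$ be the pivot (3) of the functional $K$. Proposition 1 and the chain rule for mutual information give
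$$
\sum_{n\ge1}\frac1n\,\mathbb E\big[\operatorname{Var}(\phi_M(\tilde U_n)\mid P,V)\big]\le2\sum_{n\ge1}I(K;X_n\mid X_1,\ldots,X_{n-1})\le2\log J. \tag{S1}
$$

Suppose that the cell containing $\psi$ has posterior mass $a$ to its left. Then both $U_n$ and $\tilde U_n$ lie in $[a,a+\mu_n]$, even if they are computed with different values of $V$.

The function $\phi_M$ is Lipschitz with constant $1/\varphi(M)$. For variables $A,B$ in $[-M,M]$ we have
$$
\operatorname{Var}A-\operatorname{Var}B=\operatorname{Cov}(A-B,A+B)\le4M\,\mathbb E|A-B|.
$$
Hence, for every $v$,
$$
\operatorname{Var}_P\phi_M(U_n)-C_M\,\mathbb E_P\mu_n\le\operatorname{Var}(\phi_M(\tilde U_n)\mid P,V=v).
$$
The right side is nonnegative, so it also bounds the positive part of the left side. Now apply (S1). ∎

## B Proof of Theorem 3

By the strong law of large numbers, $P$ is almost surely a measurable function of $(X_1,X_2,\ldots)$. Lévy's zero–one law therefore gives
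$$
\mathbb P(\Omega\mid\mathcal F_n)\to\mathbf 1_\Omega\quad\text{almost surely, for every }\Omega\in\sigma(P,X_1,X_2,\ldots). \tag{S2}
$$

**Lemma S1 (Restricting the prior).** *Let a superscript $E$ denote quantities computed from the prior $\Pi(\cdot\mid E)$. Under $\mathbb P(\cdot\mid P\in E)$, both $\|\Pi_n^E-\Pi_n\|_{\rm TV}$ and $U_n^E-U_n$ tend to zero almost surely, and $G_n^E-G_n\to0$ in $L^2$.*

*Proof.* We have $\Pi_n^E=\Pi_n(\cdot\mid E)$. The total variation distance is thus $\Pi_n(E^c)$, which tends to zero by (S2). It bounds $|U_n^E-U_n|$. Since $U_n^E$ is uniform, $G_n^E-G_n\to0$ in probability. Both variables have fourth moment at most $3/\Pi(E)$, so the convergence also holds in $L^2$. ∎

**Proof of (7).** By Cauchy–Schwarz, the set $\{|\psi|>B\}$ contributes at most $\{3\,\Pi(|\psi|>B)\}^{1/2}$ to each integral in (7). We may therefore assume that $|\psi|\le B$ on $E$. By Lemma S1 we may then assume that $\Pi(E)=1$.

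Partition $[-B,B]$ into $\lceil2BN^r\rceil$ intervals of length at most $N^{-r}$, and add the two remaining half-lines. For $n\le N$ we have $\mu_n\le\omega_n(n^{-r})$. By Proposition 2 and (6),
$$
\sum_{n\le N}\frac1n\,\mathbb E\operatorname{Var}_P\phi_M(U_n)\le2\log(2BN^r+3)+C_M\sum_{n\le N}\frac{\mathbb E\,\omega_n(n^{-r})}n=(2r+o(1))\log N.
$$
Also,
$$
\mathbb E\operatorname{Var}_PG_n-\mathbb E\operatorname{Var}_P\phi_M(U_n)\le2\,\|G_n-\phi_M(U_n)\|_2.
$$
The right side does not depend on $n$ and tends to zero as $M\to\infty$. This proves (7).

**Proof of (8).** Condition (6), and hence (7), holds for every $A\subset E$ with $\Pi(A)>0$. If $\liminf\operatorname{Var}_PG_n>2r$ on such a set, Fatou's lemma contradicts (7).

Next, Lemma S1 gives $\int_A\mathbb E_PG_n^2\,d\Pi\to\Pi(A)$. Together with (7), this yields
$$
\limsup_n\int_A(\mathbb E_PG_n)^2\,d\Pi\ge(1-2r)\Pi(A).
$$
The integrands are uniformly integrable, because $\int(\mathbb E_PG_n)^4\,d\Pi\le3$. By the reverse Fatou lemma, we cannot have $\limsup(\mathbb E_PG_n)^2<1-2r$ throughout $A$.

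**Proof of (9).** By (8), along a subsequence there are constants $c_n\to1$ with $\operatorname{Var}_P(c_nG_n)\le2r$. The law of $c_nG_n$ is at Kolmogorov distance at least $\kappa(r)$ from $\mathcal N(0,1)$. Since $\sup_z|\Phi(c_nz)-\Phi(z)|\to0$, the distance for $G_n$ is at least $\kappa(r)-o(1)$. ∎

## C Proof of Theorem 4

We construct nested intervals that contain $\psi$, and then use Proposition 2 to show that they shrink quickly.

Fix $\varepsilon\in(0,1/10)$. Choose $M$ so that $\operatorname{Var}\phi_M(V)>1-\varepsilon$, and put
$$
\phi=\phi_M,\qquad C=C_M,\qquad \eta=\frac{\varepsilon^2}{2C},\qquad c=\frac{\varepsilon\eta}{3C}.
$$

### C.1 Intervals from independent batches

Let $H_n(x)=\pi_n((-\infty,x))+\frac12\pi_n(\{x\})$ and $\bar H_n(x)=\mathbb E_PH_n(x)$. Both functions are nondecreasing, and $\bar H_n(\psi)=\mathbb E_PU_n$.

For $n\ge3$, let $k_n=\lceil\log^2n\rceil$. Split the first $nk_n$ observations into $k_n$ batches of size $n$. Let $\hat H_n$ be the average of the functions $H_n$ computed from these batches.

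**Lemma S2.** *Almost surely, $\|\hat H_n-\bar H_n\|_\infty\to0$.*

*Proof.* Draw one point from the posterior of each batch. Given $P$, these points are i.i.d. with mid-distribution function $\bar H_n$. Given the data, their empirical mid-distribution function has expectation $\hat H_n$. Jensen's inequality and the Dvoretzky–Kiefer–Wolfowitz inequality (Massart, 1990) give $\mathbb E_P\|\hat H_n-\bar H_n\|_\infty\le2k_n^{-1/2}$.

Changing one batch changes this norm by at most $1/k_n$. By McDiarmid (1989), the norm exceeds its mean by $t$ with probability at most $e^{-2k_nt^2}$. This is summable in $n$ for each $t>0$. ∎

Fix an integer $n_0\ge3$. Let $\Omega$ be the event that $|\psi|\le n_0$ and that, for all $n\ge n_0$,
$$
|\mathbb E_PU_n-\tfrac12|\le\tfrac c2,\qquad \operatorname{Var}_P\phi(U_n)\ge1-\varepsilon,\qquad \|\hat H_n-\bar H_n\|_\infty\le\tfrac c2.
$$
Up to a null set, the union of these events over $n_0$ contains the event that the posterior is calibrated at $P$. Define
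$$
\rho_n=\inf\{t\ge0:\ \bar H_n(\psi+t)>\tfrac12+2c\ \text{ and }\ \bar H_n(\psi-t)<\tfrac12-2c\},
$$
$$
\Gamma_n=\{x:|\hat H_n(x)-\tfrac12|\le c\},\qquad I_m=[-n_0,n_0]\cap\bigcap_{n\ge n_0,\ nk_n\le m}\Gamma_n.
$$
The number $\rho_n$ is finite and depends only on $P$. The sets $I_m$ are nested intervals, and $I_m$ is determined by $\mathcal F_m$. On $\Omega$,
$$
\psi\in\Gamma_n\subset[\psi-\rho_n,\psi+\rho_n]\quad\text{for }n\ge n_0,\qquad \psi\in I_m\quad\text{for all }m. \tag{S3}
$$

Set $a_n=0$ if $\rho_n=0$, and otherwise set
$$
a_n=\min\{H_n(\psi+\rho_n/2)-U_n,\ \ U_n-H_n(\psi-\rho_n/2)\}\in[0,1].
$$
If $\rho_n>0$, one of the two inequalities defining it fails at $t=\rho_n/2$. Hence
$$
\mathbb E_Pa_n\le3c\qquad\text{on }\Omega,\text{ for }n\ge n_0. \tag{S4}
$$

### C.2 Conditioning on early observations

For $n\ge3$, define
$$
d_n=\max_{f\in\{\phi(U_n),\,\phi(U_n)^2,\,a_n\}}\ \max_{0\le m\le n/\log^4n}\big|\mathbb E[f\mid P,\mathcal F_m]-\mathbb E_Pf\big|,\qquad \Sigma=\sum_{n\ge3}\frac{d_n}n.
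$$

**Lemma S3.** *$\mathbb E\Sigma<\infty$.*

*Proof.* Let $m=\lfloor n/\log^4n\rfloor$. If $m=0$, then $d_n=0$. Otherwise the sample contains $q\ge\lfloor\log^4n\rfloor$ disjoint blocks of size $m$.

Fix $P$. Each $f$ is symmetric in the data, so its centered conditional expectations given the individual blocks have a common variance $v$. They are orthogonal, and Bessel's inequality gives $qv\le\operatorname{Var}_Pf\le M^4$. Doob's $L^2$ maximal inequality now yields $\mathbb Ed_n=O(\log^{-2}n)$. ∎

### C.3 One stage of contraction

We define bounded stopping times $m_j$ and $\mathcal F_{m_j}$-measurable lengths $\ell_j\ge|I_{m_j}|$. Start with $m_1=n_0$ and $\ell_1=2n_0$. Given $m_j$ and $\ell_j$, put
$$
\delta_j=\ell_je^{-j},\qquad N_j=\lceil m_je^{j/\varepsilon}\rceil,\qquad m_{j+1}=N_j\wedge\inf\{m>m_j:|I_m|\le4\delta_j\}.
$$
Stage $j$ *succeeds* if $|I_{m_{j+1}}|\le4\delta_j$, and we then set $\ell_{j+1}=4\delta_j$. Otherwise it *fails*, and we set $\ell_{j+1}=\ell_j$. Its duration $D_j=\log(m_{j+1}/m_j)$ is at most $j/\varepsilon+1$. If it fails, then $D_j\ge j/\varepsilon$.

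**Lemma S4.** *Let $\beta=(2+\varepsilon)/(1-2\varepsilon)$. Almost surely on $\Omega$,*
$$
\mathbb E[D_j\mid\mathcal F_{m_j}]\le(\beta+o(1))\,j.
$$

*Proof.* Partition $I_{m_j}$ into at most $\lceil e^j\rceil$ intervals of length at most $\delta_j$, and add the two remaining half-lines. If $I_{m_j}$ is empty, use the trivial partition. Let $\mu_n$ refer to this partition, and write $\mathcal H=\sigma(P,\mathcal F_{m_j})$.

Given $\mathcal F_{m_j}$, the later observations follow model (1) with prior $\Pi_{m_j}$. Apply Proposition 2 to that model, and use $1/(n-m_j)\ge1/n$. With
$$
\Xi_n=\big(\operatorname{Var}(\phi(U_n)\mid\mathcal H)-C\,\mathbb E[\mu_n\mid\mathcal H]\big)_+,
$$
we obtain
$$
\mathbb E\Big[\sum_{n>m_j}\frac{\Xi_n}n\ \Big|\ \mathcal F_{m_j}\Big]\le2\log(e^j+3)\le2j+2. \tag{S5}
$$

*Bounding the cell mass.* For $n>m_j$, let $[a,a+\mu_n]$ be the range of posterior quantile levels of the cell containing $\psi$. Let $\chi_n$ indicate that $U_n$ is at distance less than $\eta\mu_n$ from an endpoint of this range. The ranges of the cells partition $[0,1]$, and $U_n$ is uniform given $\mathcal F_n$. Thus $\mathbb E[\chi_n\mid\mathcal F_n]\le2\eta$.

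On the $\mathcal H$-measurable event
$$
\{\psi\in I_{m_j},\ \delta_j<\rho_n/2\}, \tag{S6}
$$
the cell lies within $(\psi-\rho_n/2,\psi+\rho_n/2)$. It follows that $a_n\ge\min\{U_n-a,\ a+\mu_n-U_n\}$, and so
$$
\mu_n\le a_n/\eta+\chi_n. \tag{S7}
$$

*The relevant sample sizes.* Put $\Lambda_j=2\log^4N_j$ and
$$
\mathcal S_j=\{n:\ m_j\Lambda_j\le n<m_{j+1}/\Lambda_j\}.
$$
We have $\log N_j=O(j^2)$ with a deterministic constant. Therefore
$$
\sum_{n\in\mathcal S_j}\frac1n\ge D_j-2\log\Lambda_j-1=D_j-O(\log j). \tag{S8}
$$

Every $n\in\mathcal S_j$ satisfies $m_j\le n/\log^4n$ and $m_j<nk_n<m_{j+1}$. The stage has not ended at time $nk_n$, so (S3) gives, on $\Omega$,
$$
4\delta_j<|I_{nk_n}|\le2\rho_n.
$$
Hence (S6) holds on $\Omega\cap\{n\in\mathcal S_j\}$. On this event, (S4), (S7) and the definition of $d_n$ give
$$
\begin{aligned}
\Xi_n&\ge1-\varepsilon-(1+2M)d_n-\frac C\eta(3c+d_n)-C\,\mathbb E[\chi_n\mid\mathcal H]\\
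&=1-2\varepsilon-C'd_n-C\,\mathbb E[\chi_n\mid\mathcal H],
\end{aligned}
$$
where $C'=1+2M+C/\eta$.

*Summing.* Sum this inequality over $\mathcal S_j$ with weights $1/n$, and use (S8):
$$
(1-2\varepsilon)D_j\mathbf 1_\Omega\le\sum_{n>m_j}\frac{\Xi_n}n+C'\Sigma+C\sum_{m_j<n\le N_j}\frac{\mathbb E[\chi_n\mid\mathcal H]}n+O(\log j).
$$
Given $\mathcal F_{m_j}$, the term involving $\chi_n$ has expectation at most $2C\eta(j/\varepsilon+1)\le\varepsilon j+1$. By (S5),
$$
(1-2\varepsilon)\,\mathbb E[D_j\mathbf 1_\Omega\mid\mathcal F_{m_j}]\le(2+\varepsilon)j+C'\,\mathbb E[\Sigma\mid\mathcal F_{m_j}]+O(\log j).
$$
By Lemma S3 and martingale convergence, $\mathbb E[\Sigma\mid\mathcal F_{m_j}]$ is almost surely bounded in $j$. Finally, (S2) gives, almost surely on $\Omega$,
$$
\mathbb E[D_j\mathbf 1_{\Omega^c}\mid\mathcal F_{m_j}]\le(j/\varepsilon+1)\,\mathbb P(\Omega^c\mid\mathcal F_{m_j})=o(j).\qquad∎
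$$

### C.4 Combining the stages

Let $F_j$ indicate that stage $j$ fails. Lemma S4 and Markov's inequality give $\mathbb E[F_j\mid\mathcal F_{m_j}]\le\beta\varepsilon+o(1)$ on $\Omega$.

The variables $D_j$ and $jF_j$ are $\mathcal F_{m_{j+1}}$-measurable and bounded by a constant times $j$. Since $\sum_jj^2/j^4<\infty$, the martingale strong law shows that their conditionally centered sums up to $J$ are almost surely $o(J^2)$. Thus, almost surely on $\Omega$,
$$
\log m_{J+1}\le(\beta+o(1))\frac{J^2}2,
$$
$$
\log\frac{\ell_1}{\ell_{J+1}}=\sum_{j\le J}(j-\log4)(1-F_j)\ge(1-\beta\varepsilon-o(1))\frac{J^2}2.
$$
For $m_{J+1}\le m<m_{J+2}$ we have $|I_m|\le\ell_{J+1}$. It follows that
$$
|I_m|\le m^{-(1-\beta\varepsilon)/\beta+o(1)}.
$$

By (S3), $\psi\in I_m$ on $\Omega$. Hence $\pi_m(I_m)\ge\mathbb P(\Omega\mid\mathcal F_m)$, which tends to one on $\Omega$. We conclude that $\omega_m(m^{-r})\to1$ almost surely on $\Omega$, for every $r<(1-\beta\varepsilon)/\beta$. Take the union over $n_0$, and then let $\varepsilon\downarrow0$ along a sequence. The exponent tends to $1/2$. ∎

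## D Proof of Theorem 6

Suppose that equal-tailed coverage is asymptotically exact at all levels on a subset of $E$ of positive prior probability. By Lemma S1, we may assume that this subset has probability one. The cosine is even, so for almost every $P$,
$$
\mathbb E_P\cos(tG_n)\to e^{-t^2/2}. \tag{S9}
$$
Fix $t\ne0$. We show that $y_n(P)=\mathbb E_P\sin(tG_n)$ tends to zero in probability.

Fix an integer $k$, and split the first $kn$ observations into $k$ batches of size $n$. Let $g_i(x)=(x-\hat\psi_n^{(i)})/\hat s_n^{(i)}$ be computed from batch $i$. Given $P$, the variables $g_i(\psi)$ are i.i.d. Each differs by $o_{\mathbb P}(1)$ from the variable $G_n$ of its batch. Define
$$
Q(x)=\frac1k\sum_{i=1}^k\cos(tg_i(x)),\qquad S=\frac1k\sum_{i=1}^k\sin(tg_i(\psi)).
$$
By (S9) and conditional independence,
$$
\limsup_n\|Q(\psi)-e^{-t^2/2}\|_2\le k^{-1/2},\qquad \limsup_n\|S-y_n\|_2\le k^{-1/2}.
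$$

Draw $\psi'$ from $\pi_{kn}$, independently of $P$ given the data. Then $Q(\psi')$ has the same law as $Q(\psi)$, so
$$
\limsup_n\|Q(\psi')-Q(\psi)\|_2\le2k^{-1/2}.
$$

Let $\Delta=n^r(\psi'-\psi)/\sigma(P)$. Posterior normality at sample size $kn$ gives $k^r\Delta\Rightarrow\mathcal N(0,2)$. Also, $g_i(\psi')=g_i(\psi)+\Delta+o_{\mathbb P}(1)$. By Taylor's theorem,
$$
|Q(\psi')-Q(\psi)+t\Delta S|\le t^2\Delta^2/2+o_{\mathbb P}(1).
$$
Consequently,
$$
|y_n|\le|S-y_n|+\frac{|Q(\psi')-Q(\psi)|}{|t\Delta|}+\frac{|t\Delta|}2+o_{\mathbb P}(1).
$$
As $n\to\infty$, the first three terms are of order $k^{-1/2}$, $k^{r-1/2}$ and $k^{-r}$ in probability, with limiting tail bounds that do not depend on $k$. Since $0<r<1/2$ and $k$ is arbitrary, $y_n\to0$ in probability.

Together with (S9), this gives $|\mathbb E_Pe^{itG_n}|^2\to e^{-t^2}$ in probability. We also have $1-|\mathbb E_Pe^{itG_n}|^2\le t^2\operatorname{Var}_PG_n$. Integrating over the prior and letting $t\to0$ yields
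$$
\liminf_n\int\operatorname{Var}_P(G_n)\,d\Pi\ge1.
$$
But the hypotheses imply that the posterior is slower than $n^{-r'}$ for every $r'\in(r,1/2)$. This contradicts (7). ∎

## E Proposition 7 and the examples

### E.1 Proof of Proposition 7

The total variation distance between samples of size $n$ from $P$ and from $P_n^*$ is at most $\min\{1,\sqrt n\,h(P,P_n^*)\}$. Let $\psi^*$ be drawn from the posterior computed on a sample from $P_n^*$. The integral in (6) is then at most
$$
\mathbb P\big(P\in E,\ |\psi^*-A_n-B_n\xi_n|\le n^{-r}\big)+o(1).
$$
The variable $\xi_n$ is independent of $(\zeta_n,\psi^*)$. For every $R>0$, the last probability is therefore at most
$$
\mathbb P(P\in E,\ n^r|B_n|\le R)+2D/R.
$$
Let $n\to\infty$ and then $R\to\infty$. ∎

### E.2 Details for Examples 1 and 2

In model (2), the posterior of $\psi$ is normal with variance $s_n^2$. Given $\theta$, we have $G_n\sim\mathcal N(b_n/s_n,\ t_n^2/s_n^2)$. Here
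$$
s_n^2=\sum_j\frac1{\lambda_j+n},\qquad t_n^2=\sum_j\frac n{(\lambda_j+n)^2},\qquad b_n=\sum_j\frac{\lambda_j\theta_j}{\lambda_j+n}.
$$

For $\lambda_j=j^p$ with $p=2\alpha+1$, Riemann approximation gives $s_n^2\asymp n^{1/p-1}=n^{-2r_0}$. Thus (6) holds for every $r>r_0$. The same approximation and an integration by parts give
$$
\frac{t_n^2}{s_n^2}\to\frac{\int_0^\infty(1+x^p)^{-2}\,dx}{\int_0^\infty(1+x^p)^{-1}\,dx}=1-\frac1p=2r_0.
$$

For $\lambda_j=e^j$, both $ns_n^2$ and $nt_n^2$ equal $\log n+O(1)$. The standard normal variables $\xi_j=e^{j/2}\theta_j$ are almost surely $O(\sqrt{\log(j+1)})$. Hence
$$
\sqrt n\,|b_n|\le\sum_j|\xi_j|\,e^{-|j-\log n|/2}=O\big(\sqrt{\log\log n}\big).
$$
It follows that $G_n\Rightarrow\mathcal N(0,1)$ for almost every $\theta$.

### E.3 Details for Examples 3 and 4

The moment assumption gives $\max_k|\xi_{jk}|=2^{o(j)}$ almost surely, so the series converges uniformly. The squared coefficients of $f$ at level $j$ sum to $2^{-2j\alpha+o(j)}$. Thus $P$ almost surely determines $\alpha$. In each model, $h(P_f,P_g)\le C\|f-g\|_2$, where $C$ depends only on a bound for $\|f\|_\infty$ and $\|g\|_\infty$.

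Fix a rational $r\in(0,1/2)$ for which $E=\{\alpha/(2\alpha+1)<r\}$ has positive probability. Put
$$
b=\frac12\Big(\frac1{2\alpha+1}+\frac r\alpha\Big),\qquad j=\lceil b\log_2n\rceil.
$$
Let $\xi_n=\xi_{jk}$, where $k$ maximizes $|w_{jk}(x_0)|$. Let $\zeta_n$ consist of $(\alpha,\tau)$ and all other coefficients. The index $(j,k)$ depends only on $\alpha$, so $\xi_n$ is independent of $\zeta_n$.

On $E$ we have $1/(2\alpha+1)<b<r/\alpha$. Therefore
$$
\sqrt n\,h(P,P_n^*)=O_{\mathbb P}\big(n^{1/2-b(\alpha+1/2)}\big)\to0,\qquad n^r|B_n|\gtrsim\tau2^{-\alpha}n^{r-b\alpha}\to\infty.
$$
In Example 4, $\psi=f(x_0)-f(x_1)$ and $w_{jk}(x_1)=0$ for large $j$, so the same bounds hold. Proposition 7 and Theorem 3 give (8) almost everywhere on $E$. Taking all such rational $r$ proves (10). ∎
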